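\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\pos}{\mathrm{pos}}

\begin{document}

\noindent{\Large\bfseries Parallel strands and metric structures on hyperbolic groups}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We show that the spaces of metric structures of any two non-elementary torsion-free hyperbolic groups are isometric. In particular, Royden's theorem fails for all of these spaces. The main step is a way of choosing representatives of group elements, obtained by following parallel geodesics until they separate. It shows that every hyperbolic group has globally stable cylinders. This answers a question of Rips and Sela, previously settled for residually finite groups.

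\section{Introduction}

Much of the geometry of a surface or of a graph can be read from the lengths of its closed curves. Comparing these lengths leads to the Thurston metric on Teichm\"uller space and to the Lipschitz metric on Outer space. Both are part of a construction which makes sense for any non-elementary hyperbolic group $\Gamma$. Following Furman \cite{Furman} and Oreg\'on-Reyes \cite{Reyes}, consider the left-invariant pseudometrics on $\Gamma$ which are Gromov hyperbolic and quasi-isometric, via the identity, to a word metric. Identify $d$ and $d'$ if $|d-\lambda d'|$ is bounded for some $\lambda>0$. The quotient $\D(\Gamma)$ is the \emph{space of metric structures} of $\Gamma$, and its distance is
\[
\Delta([d],[d'])=\log\inf\{\lambda\lambda' : d'\le\lambda d+c \text{ and } d\le\lambda' d'+c \text{ for some } c\}.
\]
This space is contractible and geodesic, and $\Out(\Gamma)$ acts on it by isometries \cite{Reyes,CR}. For a free group it contains Outer space. For a surface group it contains Teichm\"uller space, and more generally all projective filling currents \cite{CR,Sapir}.

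Spaces of this kind tend to remember where they come from. Royden \cite{Royden} showed that isometries of the Teichm\"uller metric are induced by mapping classes. Walsh \cite{Walsh} did the same for the Thurston metric, and Francaviglia and Martino \cite{FM} proved the analogue for Outer space. In infinite dimension, Jyothis and Mart\'inez-Granado \cite{JMG} recently showed that the space of projective filling currents, with its asymmetric metric, determines the genus. The corresponding questions for $\D(\Gamma)$ are whether its isometries come from $\Out(\Gamma)$, and how much of $\Gamma$ it determines. To our knowledge they were open even for free groups and surface groups. Our first result says that, in the absence of torsion, nothing at all is remembered.

\begin{theorem}\label{thm:main}
If $\Gamma$ and $\Gamma'$ are non-elementary torsion-free hyperbolic groups, then $(\D(\Gamma),\Delta)$ and $(\D(\Gamma'),\Delta)$ are isometric.
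\end{theorem}

So a free group, a surface group and a torsion-free hyperbolic group with property (T) all have the same space of metric structures. The symmetries of each become symmetries of all the others.

\begin{corollary}\label{cor:royden}
Let $\Gamma$ be non-elementary, torsion-free and hyperbolic. The isometry group of $\D(\Gamma)$ contains $\Out(F_n)$ for every $n\ge3$ and the extended mapping class group of every closed orientable surface of genus $g\ge 3$. It is uncountable, so the image of $\Out(\Gamma)$ has uncountable index.
\end{corollary}

The proof rewrites the elements of one group as elements of the other. The main obstacle is that an element has many geodesic representatives, and that the usual ways of picking one are unstable: moving an endpoint by one step can change the entire path. Rips and Sela \cite{RS} met this difficulty when solving equations in hyperbolic groups. They replaced geodesics by thickenings called cylinders, showed that these can be made stable for any given finite set of triangles, and asked whether one choice can be stable for all triangles at once. Such \emph{globally stable cylinders} were constructed for cubulated hyperbolic groups by Lazarovich and Sageev \cite{LS}. The most general result we know of, due to Petyt, Spriano and Zalloum \cite{PSZ}, covers residually finite hyperbolic groups. A hyperbolic group without this property has recently been announced \cite{OpenAI}. We need no hypothesis on the group, and torsion is allowed.

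\begin{theorem}\label{thm:cylinders}
Every hyperbolic group $\Gamma$ has globally stable cylinders. That is, given a finite generating set, there are constants $\theta,k$ and sets $C(x,y)\subset\Gamma$ such that for all $g,x,y,z\in\Gamma$:
\begin{enumerate}
\item $C(gx,gy)=gC(x,y)$ and $C(y,x)=C(x,y)$;
\item $C(x,y)$ contains every geodesic from $x$ to $y$, and lies within $\theta$ of each of them;
\item inside the ball centered at $x$ whose radius is the Gromov product $(y|z)_x$, the sets $C(x,y)$ and $C(x,z)$ differ in at most $k$ elements.
\end{enumerate}
\end{theorem}

Our cylinders are moreover recognized by a finite automaton, a property that Theorem \ref{thm:main} relies on even for surface groups.

The rewriting also applies to quasimorphisms, that is, functions $q:\Gamma\to\R$ for which $q(gh)-q(g)-q(h)$ is bounded. Maps that preserve them were introduced by Hartnick and Schweitzer \cite{HS}.

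\begin{corollary}\label{cor:qm}
For $\Gamma$ and $\Gamma'$ as in Theorem \ref{thm:main}, there are maps $\Gamma\to\Gamma'$ and $\Gamma'\to\Gamma$ which pull quasimorphisms back to quasimorphisms, and whose pull-backs are inverse to each other up to bounded functions.
\end{corollary}

Two steps of the proof resemble devices used by Parlier and Xu \cite{PX} to study intersections of curves on surfaces.
\begin{enumerate}
\item A curve has several taut representatives because crossings slide along parallel strands. Parlier and Xu follow such strands until they separate, and gather everything that can slide into a cylinder, which is then canonical. We do something similar with parallel geodesics in a Cayley graph, and repeat the operation inside each family of strands so obtained. The outcome is Lemma \ref{lem:bundle}, the \emph{bundle lemma}.
\item They produce distinct curves which are hard to tell apart by inserting extra turns around a closed curve. We use the number of extra turns to store information, at a bounded cost for every length function. This is Lemma \ref{lem:twist}, the \emph{twisting lemma}.
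\end{enumerate}
None of the statements of \cite{PX} is needed. Among the other ingredients, the slicing of a cylinder is due to Rips and Sela. Cutting at synchronizing words is standard in symbolic dynamics \cite{LM}, and our two-sided states are those of Sch\"utzenberger's bimachines. Absorbing finite multiplicities by bijections of bounded displacement is familiar from work of Whyte \cite{Whyte}.

Two limitations should be mentioned. We do not treat groups with torsion in Theorem \ref{thm:main}. We also make no claim about the asymmetric metric of \cite{JMG}, which involves a normalization by entropy.

\medskip

\noindent{\bf Organization.}
Section \ref{sec:prelim} sets up notation. In Section \ref{sec:cyl} we prove the bundle lemma and Theorem \ref{thm:cylinders}. Section \ref{sec:words} replaces a group by a regular language, and Section \ref{sec:lang} provides the tools for comparing languages. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:end}. The appendix contains the verification of regularity.

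\section{Preliminaries}\label{sec:prelim}

A quantity is called \emph{bounded} if it has a bound depending only on the groups, languages, graphs, functions and constants already fixed, and not on the paths or words under discussion. We write $a\approx b$ if $|a-b|$ is bounded.

\subsection{Geodesics and strands}

Let $\Gamma$ be hyperbolic, with an ordered finite symmetric generating set $S$, word length $|\cdot|$ and word metric $d_S$. The closed $r$-neighborhood of $X\subset\Gamma$ is $N_r(X)$. Geodesics are finite, oriented, and viewed as sequences of vertices. A geodesic $s$ starts at $s^-$ and ends at $s^+$. To \emph{trim} it is to remove a bounded length from both ends.

Geodesic quadrilaterals are thin \cite[III.H]{BH}. Hence there are an integer $K\geq 1$ and a function $c(r)$ with the following property. If the corresponding endpoints of two geodesics are within $r$, then the geodesics fellow travel within $c(r)$, and any vertex of one at distance at least $c(r)$ from its ends is within $K$ of the other. We set $\rho=c(K)$.

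A geodesic $s$ is \emph{$r$-parallel} to a geodesic $t$ if $t$ has a subpath $t'$ with $d_S(s^-,t'^-)\le r$ and $d_S(s^+,t'^+)\le r$. When $r=K$ we say that $t$ \emph{runs along} $s$, and write $s\prec t$.

Given a reference geodesic $t_0$, the \emph{position} $\pos(v)$ of a vertex $v$ is the index of the first vertex of $t_0$ nearest to $v$. The \emph{interval} of a geodesic $s$ parallel to $t_0$ goes from $\pos(s^-)$ to $\pos(s^+)$. For fixed $r$, and for geodesics $s,s'$ that are $r$-parallel to $t_0$, thinness gives the following.
\begin{itemize}
\item[(P1)] The $j$-th vertex of $s$ has position $\approx\pos(s^-)+j$. For $u,v$ at bounded distance from $t_0$, we have $d_S(u,v)\approx|\pos(u)-\pos(v)|$.
\item[(P2)] There is a \emph{margin} $m$, depending on $r$, such that $s'$ runs along every subpath of $s$ of length at least $m$ whose interval lies at least $m$ inside the intervals of both $s$ and $s'$.
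\end{itemize}

If $\Gamma$ is non-elementary, then for any $g,h$ there is $f$ of bounded length with $|gfh|\approx|g|+|h|$ (see \cite{AL}). The local-to-global principle for quasi-geodesics then gives:
\begin{itemize}
\item[(P3)] There is $r$ such that, for any number of elements $g_1,\dots,g_n$ of length at least $r$, there are $x_1,\dots,x_n\in\Gamma$ and a geodesic passing in order within $r$ of $x_1,x_1g_1,\dots,x_n,x_ng_n$.
\end{itemize}

The \emph{strand} $s(x,y)$ is the geodesic from $x$ to $y$ with the lexicographically least label. A strand is determined by its endpoints, and subpaths and translates of strands are strands. The labels of strands are exactly the words accepted by some deterministic finite automaton \cite[Theorem 3.4.5 and Corollary 2.5.2]{Epstein}, which we fix.

\subsection{Words and languages}

An \emph{alphabet} is a finite set $A$ with a fixed-point-free involution $a\mapsto a^{-1}$. In this paper a \emph{language} is a set of reduced words which is closed under inversion and under taking factors (subwords of consecutive letters). It is \emph{regular} if it is accepted by a finite automaton or, equivalently, if membership depends only on the image of a word under a morphism to a finite monoid. An infinite language $R$ is \emph{irreducible} if for all $u,v\in R$ some word $uwv$ is in $R$.

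A word $\mu\in R$ is \emph{synchronizing} if $u\mu\in R$ and $\mu v\in R$ imply $u\mu v\in R$. A regular language has such a word: there are finitely many sets $\{v:\mu v\in R\}$ with $\mu\in R$, and it suffices to take one that is minimal. Any word of $R$ containing $\mu$ or $\mu^{-1}$ is then synchronizing too.

Two words, or two paths, are \emph{close} if they become equal after removing bounded prefixes and suffixes. Only boundedly many words are close to a given one. Two words are \emph{similar} if they can be written as
\[
u_0v_1u_1\cdots v_ku_k \quad\text{and}\quad u'_0v_1u'_1\cdots v_ku'_k
\]
with $k$ and the lengths of all $u_j,u'_j$ bounded.

\subsection{Quasi-additive functions}

For a language $R$, let $B(R)$ be the space of functions $\varphi:R\to\R$ with $\varphi(uv)\approx\varphi(u)+\varphi(v)$ for $uv\in R$. The values of such a function on similar words differ by a bounded amount.

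Let $B(\Gamma)$ be the space of functions $\varphi:\Gamma\to\R$ such that, for every $r$, we have $\varphi(gh)\approx\varphi(g)+\varphi(h)$ whenever $|g|+|h|-|gh|\le r$. Multiplying $g$ on either side by a generator changes $\varphi(g)$ by a bounded amount.

In both cases we have a set $W$ with an involution, here inversion, and an invariant space $B(W)$ containing the bounded functions. Let $Q(W)$ be the quotient of $B(W)$ by the bounded functions. We order it by declaring $\varphi\le\psi$ if $\varphi-\psi$ is bounded above.

A \emph{rule} from $W$ to $W'$ assigns to each $w\in W$ a list of boundedly many elements $f_j(w)\in W'$. It pulls a function $\varphi$ on $W'$ back to $w\mapsto\sum_j\varphi(f_j(w))$. We write $W\simeq W'$ if there are rules in both directions which induce mutually inverse maps between $Q(W)$ and $Q(W')$, commuting with the involutions. This is an equivalence relation, and the induced maps are linear and preserve the order.

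\begin{lemma}\label{lem:metric}
If $\Gamma\simeq\Gamma'$, then $\D(\Gamma)$ and $\D(\Gamma')$ are isometric.
\end{lemma}

\begin{proof}
Let $Q^+(\Gamma)$ be the subspace fixed by the involution. Call $\varphi\in Q^+(\Gamma)$ a \emph{unit} if every element of $Q^+(\Gamma)$ is at most a positive multiple of $\varphi$. Word length is a unit, so the units are the $\varphi$ with $\varphi\ge\varepsilon|\cdot|$ for some $\varepsilon>0$. We claim that $d\mapsto d(1,\cdot)$ identifies $\D(\Gamma)$ with the set of units up to scale. This suffices, because $\Delta$ is then expressed in terms of the linear structure and the order.

Let $[d]\in\D(\Gamma)$. A hyperbolic metric space embeds isometrically in a geodesic hyperbolic space \cite[Theorem 4.1]{BS}. Apply this to the metric quotient of $(\Gamma,d)$. Word geodesics become uniform quasi-geodesics, so by the Morse lemma $d$ is additive along them up to a bounded error. Thus $d(1,\cdot)$ belongs to $B(\Gamma)$, and it is a unit.

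Conversely, represent a unit by a symmetric function $\varphi\ge0$. Set $d(x,x)=0$ and $d(x,y)=\varphi(x^{-1}y)+c$ for $x\ne y$. Any four points of $\Gamma$ have an approximating tree with at most five edges. If each edge is given its $\varphi$-length, the resulting tree metric agrees with $\varphi(x^{-1}y)$ on the four points, up to a bounded error. So $d$ satisfies the triangle inequality for $c$ large, and it is hyperbolic. It is quasi-isometric to $d_S$ because $\varphi$ is a unit.
\end{proof}

\section{From parallel strands to stable cylinders}\label{sec:cyl}

In this section we prove Theorem \ref{thm:cylinders}. We first look at the ways in which one more strand can run beside a given family.

\subsection{Companions}

A \emph{bundle} is a non-empty finite set $T$ of pairwise disjoint strands. A \emph{companion} of $T$ is a strand $s$, disjoint from those of $T$, such that $s\prec t$ for all $t\in T$. Let $M$ be the cardinality of a ball of radius $K$. If all the strands of $T$ run along a common geodesic, then they all meet such a ball, so $|T|\le M$.

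Fix a large constant $D$. A companion $s'$ \emph{overtakes} a companion $s\neq s'$ if, for each sign $\epsilon$, one of the following holds:
\begin{itemize}
\item $s^\epsilon=s'^\epsilon$;
\item $s^\epsilon$ is within $2K$ of a vertex of $s'$ whose distance to $s'^\epsilon$ is at least $D$.
\end{itemize}
A companion is \emph{maximal} if no companion overtakes it. These definitions do not single out a strand of $T$. In proofs, however, we measure positions along some $t_0\in T$. By (P1) we can choose $D$, depending only on $\Gamma$ and $S$, so that in the second alternative $s'^\epsilon$ lies strictly further out than $s^\epsilon$.

\begin{lemma}\label{lem:comp}
The following hold, with bounds independent of $T$.
\begin{enumerate}
\item Overtaking enlarges intervals, and the interval of any companion is contained in that of a maximal companion.
\item There is $m_0$ such that, for companions $s$ and $s'$, the second alternative holds for any endpoint of $s$ whose position is at least $m_0$ inside the interval of $s'$.
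\item Each vertex lies on boundedly many maximal companions.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from the choice of $D$, as there are finitely many companions. For the second, the endpoint is within $K$ of a vertex of $t_0$. This vertex is deep inside the subpath of $t_0$ that fellow travels $s'$, so it is within $K$ of a vertex of $s'$ far from the ends of $s'$.

For the third, fix a vertex $v$. Boundedly many strands through $v$ have length below a given constant, so we only count those that are long compared with $m_0$. Cut each of them at $v$, and sort them by the state of the automaton after reading the first part. Let $s=s_1s_2$ and $s'=s_1's_2'$ be maximal companions in the same class. Then $s_1s_2'$ is a strand disjoint from $T$.

Suppose that $\pos(s^-)\le\pos(s'^-)-m_0$. The endpoints of $s_1s'_2$ are within $K$ of each $t\in T$. They appear along $t$ in the right order, by (P1) and because $s_1s_2'$ is long. So $s_1s_2'$ is a companion, and by the second point it overtakes $s'$. This is impossible. The same argument applies with $s$ and $s'$ exchanged, and at the other end. Hence the initial vertices of the strands in one class are at bounded distance from each other, and so are the terminal ones. A strand is determined by its endpoints, so each class is bounded.
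\end{proof}

\subsection{The bundle lemma}

A \emph{chain} for $T$ is a sequence $s_1,\dots,s_n$ in which each $s_j$ is a maximal companion of $T\cup\{s_1,\dots,s_{j-1}\}$. It has fewer than $M$ terms. Let $Z(T)$ be the set of vertices which lie on a strand of $T$ or on a term of a chain. Thus $Z(T)$ is the union of $T$ and of the sets $Z(T\cup\{s\})$, where $s$ ranges over the maximal companions. Note that
\begin{equation}\label{eq:near}
\text{every vertex of $Z(T\cup\{s\})$ lies on $T$ or in $N_\rho(s)$.}
\end{equation}

The bundle lemma says that $Z(T)$ forgets which strands we started from. Informally, the reason is this. Where there is room for one more strand, the construction adds one and starts afresh. Where no strand can get through, no information gets through either.

\begin{lemma}[The bundle lemma]\label{lem:bundle}
For every $r$ there is a constant with the following property. If $I$ is a geodesic and all strands of two bundles $T$ and $T'$ run along $I$, then the number of vertices of $N_r(I)$ that belong to exactly one of $Z(T)$ and $Z(T')$ is at most this constant.
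\end{lemma}

\begin{proof}
Fix $r$, and write $X\approx_I X'$ if $X$ and $X'$ differ in boundedly many vertices of $N_r(I)$. This is automatic when $I$ has bounded length. We are therefore free to cut $I$ into boundedly many segments, to trim these, and to discard the short ones.

We prove the lemma for bundles with at least $k$ strands, by descending induction on $k$. For $k>M$ there is nothing to prove. Assume the statement for $k+1$, and let $T,T'$ have at least $k$ strands.

\medskip
\noindent{\bf Step 1.} \emph{If a strand $s$ disjoint from $T$ runs along $I$, then $Z(T)\approx_I Z(T\cup\{s\})$.}

By (P2), $s$ has a subpath $s_*$ which is a companion of $T$ and whose interval is that of $I$ up to a bounded error. Let $s_1,\dots,s_n$ be the maximal companions of $T$ that meet $N_{r+\rho}(I)$. By \eqref{eq:near}, the others add nothing to $Z(T)\cap N_r(I)$. No $s_j$ is overtaken by $s_*$, so by Lemma \ref{lem:comp}(2) each one passes at bounded distance from an end of $I$. By Lemma \ref{lem:comp}(3), $n$ is bounded.

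Let $I_j$ be the part of $I$ whose positions lie in the interval of $s_j$, trimmed so that all strands of $T\cup\{s,s_j\}$ run along it. We take it to be empty if it is short. By the induction hypothesis,
\[
Z(T\cup\{s_j\})\approx_{I_j}Z(T\cup\{s\}).
\]
By \eqref{eq:near} and (P1), only boundedly many vertices of $Z(T\cup\{s_j\})$ that are not on $T$ lie in $N_r(I)\setminus N_r(I_j)$. Taking the union over $j$, all but boundedly many vertices of $Z(T)\cap N_r(I)$ belong to $Z(T\cup\{s\})$.

Conversely, by Lemma \ref{lem:comp}(1), the interval of some $s_j$ contains that of $s_*$. For this $j$ the set $I\setminus I_j$ is bounded. As $Z(T)\supset Z(T\cup\{s_j\})$, the opposite inclusion also holds up to boundedly many vertices.

\medskip
\noindent{\bf Step 2.} \emph{Suppose there is a bijection $t\mapsto t'$ from $T$ to $T'$ such that $t$ and $t'$ have a common subpath running along $I$. Then $Z(T)\approx_I Z(T')$.}

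We measure positions along $t_0$ and $t_0'$, numbered so as to agree on their common subpath. Trim $I$ by a large constant $m_1$ to get $J$. Let $J_-$ be the longest initial segment of $J$ along which runs some strand $s$ disjoint from both $T$ and $T'$. By Step 1 and the induction hypothesis,
\[
Z(T)\approx_{J_-}Z(T\cup\{s\})\approx_{J_-}Z(T'\cup\{s\})\approx_{J_-}Z(T').
\]
The same holds for the longest terminal segment $J_+$ with this property. Either segment may be empty. Remove both from $J$, and trim what is left by a large constant $m_2$ to get $J_0$. We show that $Z(T)$ and $Z(T')$ agree exactly on $N_r(J_0)$.

Call a companion of $T$ or $T'$ \emph{inner} if its interval sticks out of that of $J$ by at most the margin $m$ of (P2). If $m_1$ is large, the two bundles coincide on the $(\rho+K)$-neighborhood of an inner companion $s$. So $s$ is a companion of both. Moreover $T\cup\{s\}$ and $T'\cup\{s\}$ have the same chains, since every strand involved in the definition of these chains lies in $N_\rho(s)$.

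Now let $s$ be a companion of either bundle which meets $N_{r+\rho}(J_0)$, or which overtakes one that does. Its interval comes within bounded distance of that of $J_0$, with a bound independent of $m_1$ and $m_2$. We claim that $s$ is inner. Otherwise it sticks out, say on the left, and it has a subpath which starts about $m$ before $J$ and ends near $J_0$. This subpath lies where the bundles coincide, so it is disjoint from both. If $m_2$ is large, (P2) shows that it runs along an initial segment of $J$ longer than $J_-$, a contradiction.

It follows that $T$ and $T'$ have the same maximal companions meeting $N_{r+\rho}(J_0)$, and the same chains starting with them. By \eqref{eq:near}, this proves Step 2.

\medskip
\noindent{\bf Step 3.} \emph{The general case.}

Take $t\in T$ and $t'\in T'$, and consider their subpaths that fellow travel $I$. If these share two vertices which are far apart, they visit them in the same order, and so they coincide in between, because subpaths of strands are strands. Up to bounded errors, $t$ and $t'$ therefore coincide over one interval and are disjoint over the rest of $I$.

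There are at most $M^2$ such pairs. After cutting $I$ into boundedly many segments and trimming, we may assume that every strand of either bundle is of one of two kinds. Either it is \emph{matched}: it shares a subpath running along $I$ with a strand of the other bundle, necessarily unique. Or it has a subpath which runs along $I$ and is disjoint from the other bundle.

If all strands are matched, Step 2 applies. Otherwise, say that a strand of $T'$ is unmatched. Step 1 lets us replace $T$ by a bundle with at least $k+1$ strands. If $|T'|\ge k+1$, we conclude by induction. If $|T'|=k$, then $|T'|\le|T|$, so the original bundle $T$ had an unmatched strand as well. We enlarge $T'$ by Step 1, and again conclude by induction.
\end{proof}

\subsection{The proof of Theorem \ref{thm:cylinders}}

Define
\[
C(x,y)=N_{c(0)}\Big(Z\big(\{s(x,y)\}\big)\cup Z\big(\{s(y,x)\}\big)\Big).
\]
This is symmetric and equivariant. Any two geodesics with the same endpoints are within $c(0)$ of each other, and $Z(\{s\})\subset N_\rho(s)$. So the second property holds with $\theta=\rho+2c(0)$.

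Suppose that a geodesic $I$ is $r$-parallel to both $s(x,y)$ and $s(x',y')$. After trimming $I$, both strands run along it, and $s(y,x)$ and $s(y',x')$ run along its reverse. Two applications of the bundle lemma, with radius $r+c(0)$, show that
\begin{equation}\label{eq:stable}
\text{$C(x,y)$ and $C(x',y')$ differ in boundedly many vertices of $N_r(I)$,}
\end{equation}
with a bound depending only on $r$.

Given $x,y,z$, let $I$ be the initial segment of $s(x,y)$ of length $\lfloor(y|z)_x\rfloor$. For a uniform $r$, it is $r$-parallel to $s(x,y)$ and $s(x,z)$, and $N_r(I)$ contains the parts of $C(x,y)$ and $C(x,z)$ within distance $(y|z)_x$ of $x$. The third property now follows from \eqref{eq:stable}. \qed

\section{From cylinders to words}\label{sec:words}

From here on, $\Gamma$ is non-elementary and torsion-free. The goal of this section is the following.

\begin{proposition}\label{prop:language}
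There is an irreducible regular language $R$ with $\Gamma\simeq R$.
\end{proposition}

\subsection{Slicing a cylinder}

We follow Rips and Sela \cite{RS}. Fix $D'>4\theta$, large in terms of $\theta$, $K$ and $\rho$. For $u,v\in C(x,y)$, write $u<v$ if $d_S(u,v)>D'$ and $d_S(x,u)<d_S(x,v)$. For vertices more than $D'$ apart, this is the order of their positions along $s(x,y)$. It is reversed when $x$ and $y$ are exchanged. If $s(x,y)$ runs along $I$, then near $I$ and away from its ends it is also the order of positions along $I$.

The \emph{height} of $v\in C(x,y)$ is
\[
h(v)=\#\{u\in C(x,y):u<v\}-\#\{u\in C(x,y):v<u\}.
\]
Suppose $\pos(v')-\pos(v)=n\ge0$. A vertex $u$ contributes $2$ to $h(v')-h(v)$ if its position is well inside the interval between those of $v$ and $v'$, and $0$ if it is well outside. Each position is taken by at least one vertex of the cylinder, and by boundedly many. So there is a constant $c_1$ with
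\begin{equation}\label{eq:height}
2n-c_1\le h(v')-h(v)\le c_1n+c_1 .
\end{equation}
Moreover $h(v')-h(v)$ only depends on the cylinder and on the relation $<$ within bounded distance of the stretch from $v$ to $v'$.

The \emph{slices} are the non-empty level sets of $h$, in increasing order. Since $\Gamma$ is torsion-free, it acts freely on its non-empty finite subsets, so we can mark one point in each of them equivariantly. Let $b_0,\dots,b_l$ be the marked points of the slices. They are distinct. By \eqref{eq:height}, they form a uniform quasi-geodesic with bounded steps, from near $x$ to near $y$, along which the position never drops by more than a bounded amount. Set
\[
\sigma(x,y)=(b_0^{-1}b_1)(b_1^{-1}b_2)\cdots(b_{l-1}^{-1}b_l).
\]
This is a word over a fixed finite symmetric set $A\subset\Gamma\setminus\{1\}$, which is an alphabet because $\Gamma$ has no involutions. The word is reduced, it only depends on $x^{-1}y$, and $\sigma(y,x)=\sigma(x,y)^{-1}$. We write $\sigma(g)=\sigma(1,g)$.

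\begin{lemma}\label{lem:similar}
Take two cylinders, and in each a subpath of the path of marked points. If the corresponding endpoints of these subpaths are within $r$, then the words they spell are similar, with bounds depending only on $r$.
\end{lemma}

\begin{proof}
Let $I$ be a geodesic between the endpoints of the first subpath. If $I$ is short, so are both words. Otherwise \eqref{eq:stable} applies. Remove from $I$ bounded neighborhoods of its ends and of the vertices where the cylinders differ. Boundedly many segments remain. Near each of them the two cylinders coincide and carry the same relation $<$, so their heights differ by a constant. The slices there, and their order, are thus the same. Only boundedly many slices of the two subpaths are left over.
\end{proof}

\subsection{The proof of Proposition \ref{prop:language}}

Let $L$ be the language of all factors of the words $\sigma(g)$. It is regular, as we check in Appendix \ref{app}. For $w\in L$, let $[w]\in\Gamma$ be the product of its letters.

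The rules $w\mapsto[w]$ and $g\mapsto\sigma(g)$ show that $\Gamma\simeq L$. Indeed, the words of $L$ are uniform quasi-geodesics, so the first rule pulls $B(\Gamma)$ back into $B(L)$. If $|g|+|h|-|gh|\le r$, cut $\sigma(gh)$ at a marked point near $g$. By Lemma \ref{lem:similar}, the two parts are similar to $\sigma(g)$ and $\sigma(h)$. So the second rule pulls $B(L)$ back into $B(\Gamma)$. Finally, $[\sigma(g)]$ differs from $g$ by bounded factors on the left and right, $\sigma([w])$ is similar to $w$, and both rules commute with inversion.

It remains to achieve irreducibility. Being regular and closed under factors, $L$ is the set of labels of all paths in a finite labelled directed graph. Let $L_1,\dots,L_p$ be the sets of labels of paths in its strongly connected components. We claim that for some $j$ and $N$,
\begin{equation}\label{eq:cover}
\text{each word of $L$ is a product of at most $N$ factors, each a letter or a word of $L_j$.}
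\end{equation}
If not, take $N$ large and choose for each $j$ a counterexample $w_j\in L$. Repeat the list $w_1,\dots,w_p$ a total of $p+1$ times. By (P3) and Lemma \ref{lem:similar}, some $\sigma(g)$ contains disjoint factors, in order, which are similar to the terms of this list. The bounds do not depend on $N$. A path labelled $\sigma(g)$ changes component fewer than $p$ times, so one full repetition is read inside one component, say the $j$-th. Then $w_j$ is similar to a word of $L_j$, which is absurd for $N$ large.

Let $R=L_j$ satisfy \eqref{eq:cover}. It is infinite, regular and closed under factors, and any two of its words can be joined within it. To see that it is closed under inversion, take $w\in R$, which we may assume has at least two letters. Some word of $R$ contains $N+1$ disjoint copies of $w$. Applying \eqref{eq:cover} to its inverse, we find that $w^{-1}\in R$.

Finally $L\simeq R$. One rule is the inclusion, and the other lists the factors in \eqref{eq:cover} that belong to $R$. Two such factorizations of a word have a common refinement with boundedly many terms, so the pull-back of a function in $B(R)$ does not depend on the choice, up to a bounded error. It therefore belongs to $B(L)$, and the two pull-backs are mutually inverse. \qed

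\section{Pairs of languages}\label{sec:lang}

To compare languages, we cut their words into long pieces and record how the pieces fit together in a graph. We first show that the shape of this graph does not matter.

A \emph{graph} has finitely many vertices, possibly infinitely many directed edges, and fixed-point-free involutions $v\mapsto\bar v$ and $e\mapsto\bar e$. If $e$ goes from $u$ to $v$, then $\bar e$ goes from $\bar v$ to $\bar u$, so paths can be reversed. Paths of length zero are allowed, and subgraphs are invariant under the involutions.

Let $Y$ be a language. A graph \emph{over $Y$} has a label $\lambda(e)\in Y$ on each edge, with $\lambda(\bar e)=\lambda(e)^{-1}$. We identify such a graph $G$ with its set of finite paths. We let $B(G)$ consist of the functions $\varphi$ on paths such that
\[
\varphi(pq)\approx\varphi(p)+\varphi(q),\qquad \varphi(e)\approx\psi(\lambda(e))\ \text{ for all edges $e$},
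\]
for some $\psi\in B(Y)$. The graph is \emph{full} if it is strongly connected, each word labels boundedly many edges, and each word of $Y$ is close to a label.

\subsection{The twisting lemma}

Let $H$ be a finite strongly connected graph. We want to hide a finite amount of information in a path of $H$, in such a way that every path arises exactly once.

A \emph{port} is a non-empty finite set $X$ with a map $v$ to the vertices of $H$. For ports $X$ and $X'$, let $P(X,X')$ be the set of triples $(x,p,y)$ where $x\in X$, $y\in X'$, and $p$ is a path of $H$ from $v(x)$ to $\overline{v(y)}$. The reverse of $(x,p,y)$ is $(y,\bar p,x)$.

\begin{lemma}[The twisting lemma]\label{lem:twist}
Given finitely many pairs of ports $(X_\alpha,X'_\alpha)$, there are bijections
\[
P(X_\alpha,X_\beta)\to P(X'_\alpha,X'_\beta)
\]
which commute with reversal and replace each path by a close one.
\end{lemma}

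\begin{proof}
The graph $H$ is not a single cycle, since a reflection of a cycle fixes a vertex or an edge. So two different edges $e_1,e_2$ leave some vertex $u$. Let $a$ be a closed path that begins with $e_1$.

For each $\alpha$, pick $x'_\alpha\in X'_\alpha$ and a path from $v(x'_\alpha)$ to $u$. If $x$ is the $j$-th element of $X_\alpha$, let $q_x$ follow this path, turn $j$ times around $a$, leave by $e_2$, and continue to $v(x)$. For a given $\alpha$, none of the $q_x$ is a prefix of another. Hence
\[
(x,p,y)\mapsto(x'_\alpha,\ q_x\,p\,\bar q_y,\ x'_\beta)
\]
defines injections $P(X_\alpha,X_\beta)\to P(X'_\alpha,X'_\beta)$ which commute with reversal. We build injections in the other direction in the same way. The Cantor--Schr\"oder--Bernstein bijections are canonically determined by these injections, so they also commute with reversal. At each point they agree with one injection or with the inverse of the other, so they only add or remove bounded ends.
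\end{proof}

We write $H+E$ for a graph obtained by adding a set of edges $E$ to $H$, without adding vertices.

\begin{lemma}\label{lem:merge}
Let $H+E$ and $H+E'$ be graphs over $Y$. Let $\pi:E\to E'$ be a surjection with bounded fibers which commutes with reversal, and such that $\lambda(\pi e)$ is close to $\lambda(e)$. Then $H+E\simeq H+E'$.
\end{lemma}

Note that $\pi$ is not required to respect endpoints.

\begin{proof}
Fix a vertex $o$. It is enough to treat two special cases: either $\pi$ is a bijection, or all edges of $E$ and $E'$ go from $o$ to $\bar o$. Indeed, the first case allows us to move all these edges so that the second applies.

In each case we attach to every $e'\in E'$ a pair of ports $(X_{e'},X'_{e'})$, taken from a finite list. The port $X'_{e'}$ is a single point, sent to the terminal vertex of $e'$.
\begin{itemize}
\item In the first case, $X_{e'}$ is a single point, sent to the terminal vertex of $\pi^{-1}(e')$.
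\item In the second, choose one edge $e'$ in each pair $\{e',\bar e'\}$ and number its fiber $1,\dots,n$. Give $\bar e$ the same number as $e$. Let $X_{e'}=\{1,\dots,n\}$ and let $X_{\bar e'}$ be a single point, all sent to $\bar o$.
\end{itemize}

A path of $H+E$ has the form $p_0e_1p_1\cdots e_np_n$, with $e_j\in E$ and the $p_j$ paths of $H$. Call $e_1p_1\cdots p_{n-1}e_n$ its \emph{core}. Up to the choice of $e_1$ and $e_n$ within their fibers, a core amounts to an arbitrary sequence $e'_1,\dots,e'_n$ in $E'$ together with arbitrary elements of
\[
P(X_{e'_j},X_{\bar e'_{j+1}}),\qquad 1\le j<n.
\]
In the second case, the number of each edge is recorded on exactly one of its two sides. Cores in $H+E'$ have the same description with the ports $X'$. Applying the twisting lemma for each $j$ therefore turns a core into a core $\pi(e_1)p'_1\cdots p'_{n-1}\pi(e_n)$, with $p'_j$ close to $p_j$.

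Our rule sends a path to the list formed by $p_0$, the new core and $p_n$, and sends a path of $H$ to itself. It commutes with reversal. Let $\varphi\in B(H+E')$. If a path is cut inside $p_j=uv$, then $\varphi(p'_j)\approx\varphi(p_j)\approx\varphi(u)+\varphi(v)$, and the other $p'_i$ are unaffected. Also $\varphi(\pi e)\approx\psi(\lambda(\pi e))\approx\psi(\lambda(e))$. So the pull-back of $\varphi$ is in $B(H+E)$.

The rule in the other direction uses the inverse bijections, and gives the number $1$ to a first or last edge whose number is not recorded. Either composition restores a core, except that its first and last edges may move within their fibers. This has a bounded effect on the functions considered.
\end{proof}

\begin{proposition}\label{prop:full}
Any two full graphs over an infinite language $Y$ are equivalent.
\end{proposition}

\begin{proof}
Write the graphs as $H_1+E_1$ and $H_2+E_2$, with $H_i$ finite and strongly connected. The sets $E_i$ are infinite and, after increasing the bounds, each word of $Y$ is close to the label of an edge of $E_i$.

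Subdividing a pair of edges $e,\bar e$ of $H_i$ adds a pair of vertices. It does not change the equivalence class, as paths correspond up to bounded ends. So we may assume that the two graphs have the same vertices, with the same involution. Let $G$ be the graph on these vertices whose edges are those of $H_1$, $E_1$, $H_2$ and $E_2$.

Let $\pi$ be the identity on $E_1$, and let it send each edge of $H_2$ and $E_2$ to an edge of $E_1$ with a close label, compatibly with reversal. Its fibers are bounded. By Lemma \ref{lem:merge}, $G\simeq H_1+E_1$. In the same way $G\simeq H_2+E_2$.
\end{proof}

\subsection{Cutting words into pieces}

\begin{lemma}\label{lem:cut}
In each of the following situations, $R$ is equivalent to a full graph over $Y$.
\begin{itemize}
\item[(a)] $R$ is regular and irreducible, $\mu\in R$ is synchronizing with at least two letters, and $Y$ consists of the words of $R$ that contain neither $\mu$ nor $\mu^{-1}$.
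\item[(b)] $R$ consists of all reduced words over an alphabet with at least four letters, $Y$ is a regular language containing all the letters, and some letter $z$ occurs in no longer word of $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
In both situations $Y\subsetneq R$ are regular, $R$ is irreducible, $Y$ contains the letters of $R$, and every word of $R\setminus Y$ is synchronizing for $R$. Choose a morphism $\eta$ from words to a finite monoid such that $\eta(w)$ determines whether $w$ is empty, its first and last letters, whether it lies in $R$, whether it lies in $Y$, and $\eta(w^{-1})$.

Call a bi-infinite word \emph{generic} if all its finite factors are in $R$, and each of its half-lines has a factor outside $Y$. By irreducibility, there is a generic word in which every word of $R$ occurs infinitely often in both directions. A \emph{place} is a gap between consecutive letters. A \emph{cut} is a place at which some maximal factor belonging to $Y$ begins or ends. A \emph{piece} is the factor between two consecutive cuts. Pieces belong to $Y$.

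\medskip
\noindent{\bf A factor in $Y$ contains boundedly many cuts.}
Let it extend from place $p$ to place $q$. A maximal factor which ends strictly between $p$ and $q$ must begin before $p$. The value of $\eta$ on its part before $p$ determines where it ends. So there are boundedly many such endpoints, and the same goes for initial points.

\medskip
\noindent{\bf The graph.}
At a given place, list the values of $\eta$ on the factors ending there, by increasing length, from the empty word up to and including the first one not in $Y$. Keep only the first occurrence of each value. This is the \emph{left state}. Together with the next letter $a$, it determines the next left state: multiply the entries by $\eta(a)$, put the identity in front, truncate and delete repetitions. The \emph{right state} is defined symmetrically, and the \emph{state} is the pair.

There are finitely many states. The state of a place is determined by a finite factor around it. It determines the two adjacent letters, and also whether the place is a cut. For instance, a maximal factor ends there exactly when some factor in $Y$ ending there leaves $Y$ upon adding the next letter.

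Suppose two generic words have the same state at some place. Then the past of the first followed by the future of the second is generic. Indeed, the shortest suffixes $u,u'$ of the two pasts that are not in $Y$ satisfy $\eta(u)=\eta(u')$. So $u$ can be followed in $R$ by the second future, and $u$ is synchronizing. The new word has the states of the first word on the left and those of the second on the right.

Let the vertices of $G$ be the states that occur at cuts. Let its edges be the triples (state, piece, state) that occur, labelled by the piece. By the previous paragraph, every path of $G$ occurs in a generic word, and in particular spells a word of $R$. Inverting generic words defines the involutions. They have no fixed points because words are reduced. The generic word containing all words of $R$ shows that $G$ is strongly connected, and clearly each word labels boundedly many edges.

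To see that $G$ is full, let $w\in Y$ be long. In situation (b), $w$ is a piece of any generic word containing $zwz$. In situation (a), some word $\mu uwv\mu$ lies in $R$. We can choose $u$ and $v$ depending only on $\eta(w)$, so of bounded length. Every cut lies inside an occurrence of $\mu^{\pm1}$, and every such occurrence contains a cut. So the piece containing the middle of $w$ is close to $w$.

\medskip
\noindent{\bf The equivalence.}
Sending a path to the word it spells pulls $B(R)$ back into $B(G)$ and commutes with the involutions. Conversely, let $\varphi\in B(G)$, with associated function $\psi\in B(Y)$. Write an occurrence of $w\in R$ in a generic word as $w_0\,p\,w_1$, where $p$ is the path between its first and last cuts. Give it the value
\[
\psi(w_0)+\varphi(p)+\psi(w_1),
\]
or $\psi(w)$ if there is no cut. As $G$ is full, each term $\psi(\cdot)$ can be replaced by the value of $\varphi$ on an edge with a close label. So, once an occurrence is chosen for each $w$, this is given by a rule.

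Within a generic word, the value is additive up to a bounded error. For $w\in Y$ it is $\approx\psi(w)$, since $w$ contains boundedly many cuts. For general $w$, remove the shortest prefix and the shortest suffix that are not in $Y$. Each is a product of two words of $Y$, and if they overlap then $w$ is a product of at most four. In the remaining middle part, all states are determined by $w$. Hence, up to a bounded error, the value does not depend on the occurrence. It therefore defines an element of $B(R)$, and the two constructions are mutually inverse.
\end{proof}

\section{How much does a space of metric structures remember?}\label{sec:end}

\subsection{The proof of Theorem \ref{thm:main}}

Let $R$ be the language given by Proposition \ref{prop:language}. Being infinite and regular, it contains all powers of some non-empty word $w$. By irreducibility, there is $\mu\in R$ containing $w$, $w^{-1}$ and a synchronizing word. Then $\mu$ is synchronizing. In a free group $w$ is not conjugate to $w^{-1}$, so no positive power of $w$ contains $w^{-1}$. Hence the language $Y$ of words of $R$ avoiding $\mu^{\pm1}$ is infinite. By Lemma \ref{lem:cut}(a), $R$ is equivalent to a full graph $G$ over $Y$.

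Let $A'$ be any alphabet strictly containing that of $R$, with at least four letters, and let $F(A')$ be the language of all its reduced words. The language $Y'=Y\cup A'$ differs from $Y$ by finitely many one-letter words. So $G$ is also a full graph over $Y'$, with the same space $B(G)$. By Lemma \ref{lem:cut}(b), $F(A')$ is equivalent to a full graph $G'$ over $Y'$. Proposition \ref{prop:full} now gives
\[
\Gamma\simeq R\simeq G\simeq G'\simeq F(A').
\]
One alphabet $A'$ can be used for both $\Gamma$ and $\Gamma'$. Therefore $\Gamma\simeq\Gamma'$, and Lemma \ref{lem:metric} completes the proof. \qed

\subsection{Isometries and quasimorphisms}

\begin{proof}[Proof of Corollary \ref{cor:royden}]
The groups listed act faithfully on Outer space and on Teichm\"uller space respectively. These spaces embed equivariantly in the corresponding spaces of metric structures \cite{Reyes}, which are isometric to $\D(\Gamma)$.

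For uncountability we may take $\Gamma$ free on $a$ and $b$. We use a construction that appears in \cite{HS} for quasimorphisms. Let $\tau$ be a permutation of the positive integers with $|\tau(n)-n|$ bounded. These permutations form an uncountable group. Let $f_\tau$ replace each maximal power $a^{\pm n}$ in a reduced word by $a^{\pm\tau(n)}$. Composition with $f_\tau$ preserves $B(\Gamma)$ and commutes with inversion. As in Lemma \ref{lem:metric}, it induces an isometry of $\D(\Gamma)$.

If this isometry is trivial, the linear map on $Q^+(\Gamma)$ preserves the ray of every unit, so it is scalar. It fixes the function counting the letters $b^{\pm1}$, so it is the identity. Now let $\varphi_n$ count the maximal powers equal to $a^{\pm n}$. Then $\varphi_{\tau(n)}\circ f_\tau=\varphi_n$, so $\varphi_{\tau(n)}-\varphi_n$ is bounded. Evaluating on the powers of $a^nb$ gives $\tau(n)=n$. Hence distinct permutations give distinct isometries. Finally, $\Out(\Gamma)$ is countable for any finitely generated group.
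\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qm}]
The quasimorphisms of $\Gamma$ are exactly the $\varphi\in B(\Gamma)$ with $\varphi(g^{-1})\approx-\varphi(g)$. One inclusion is immediate, and the other follows by cutting a geodesic triangle at its center. So the equivalence $\Gamma\simeq\Gamma'$ matches quasimorphisms with quasimorphisms. Replace the list $f_1(g),\dots,f_k(g)$ in each of the two rules by the product $f_1(g)\cdots f_k(g)$. This changes the pull-back of a quasimorphism by a bounded function, and gives the required maps.
\end{proof}

\appendix

\section{Regularity of the language of slices}\label{app}

Here we check that the words $\sigma(g)$ of Section \ref{sec:words} are those accepted by some finite automaton. The same is then true of their factors. We use the theorem of B\"uchi, Elgot and Trakhtenbrot (see \cite{Buchi}): a set of finite words is accepted by a finite automaton if and only if it is defined by a monadic second-order formula. Such a formula may refer to the order of the indices and to the letter at an index, and may quantify over indices and over sets of indices.

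Let $w$ be the label of the strand $s(1,g)$, with vertices $x_0,\dots,x_n$. Everything used in constructing $C(1,g)$ lies in $\Omega=N_\theta(s(1,g))$. Give the vertex $x_jb$, where $|b|\le\theta$, the \emph{name} $(j,b)$. For fixed $f\in\Gamma$, the equality $x_jbf=x_{j'}b'$ forces $|j-j'|\le2\theta+|f|$, and is decided by the letters of $w$ between $j$ and $j'$. So formulas about $w$ can quantify over vertices and subsets of $\Omega$. They can also express equality, multiplication by a fixed element, and comparison of a distance with a fixed constant.

A strand in $\Omega$ is given by its set of vertices and its two ends. To say that these data form a strand, we say that the set spans an induced path with those ends, and that it can be labelled by states so as to give an accepting run of the automaton for strands. This is a formula, and so is the order along the path. It follows that the relation $\prec$ is definable. For each fixed number of strands, so are companions, overtaking and maximality. Chains have fewer than $M$ terms, so membership in $C(1,g)$ is definable.

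Since $D'>4\theta$, the relation $u<v$ can be read from the names of $u$ and $v$ and from whether $d_S(u,v)>D'$. For vertices at bounded distance, the difference of heights is then computed from a bounded window. By \eqref{eq:height}, the following are therefore definable: being a marked point, being the first or the last one, and the letter of $A$ leading from a marked point to the next. Decorate $w$ with this information at every name. The decorated words are those accepted by some finite automaton.

A second, non-deterministic, automaton now reads a word over $A$. It guesses a decorated word from left to right and feeds it to the first automaton. It remembers a window of bounded length, together with a name in this window for the current marked point. It checks that the letters it reads lead from the first marked point to the last. A bounded window is enough, because the path of marked points has bounded steps and its position never drops by more than a bounded amount. This automaton accepts exactly the words $\sigma(g)$.

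\begin{thebibliography}{99}

\bibitem{AL} G. Arzhantseva and I. Lysenok, Growth tightness for word hyperbolic groups, \emph{Math. Z.} 241 (2002).

\bibitem{BS} M. Bonk and O. Schramm, Embeddings of Gromov hyperbolic spaces, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Buchi} J. R. B\"uchi, Weak second-order arithmetic and finite automata, \emph{Z. Math. Logik Grundlagen Math.} 6 (1960).

\bibitem{CR} S. Cantrell and E. Reyes, Manhattan geodesics and the boundary of the space of metric structures on hyperbolic groups, arXiv:2210.07136.

\bibitem{Epstein} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{FM} S. Francaviglia and A. Martino, The isometry group of Outer Space, \emph{Adv. Math.} 231 (2012).

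\bibitem{Furman} A. Furman, Coarse-geometric perspective on negatively curved manifolds and groups, in \emph{Rigidity in dynamics and geometry}, Springer, 2002.

\bibitem{HS} T. Hartnick and P. Schweitzer, On quasioutomorphism groups of free groups and their transitivity properties, \emph{J. Algebra} 450 (2016).

\bibitem{JMG} M. Jyothis and D. Mart\'inez-Granado, Horoboundary and rigidity of filling geodesic currents, arXiv:2601.02059.

\bibitem{LS} N. Lazarovich and M. Sageev, Globally stable cylinders for hyperbolic cubulated groups, arXiv preprint.

\bibitem{LM} D. Lind and B. Marcus, \emph{An introduction to symbolic dynamics and coding}, Cambridge University Press, 1995.

\bibitem{OpenAI} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Reyes} E. Oreg\'on-Reyes, The space of metric structures on hyperbolic groups, arXiv:2204.12545.

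\bibitem{PX} H. Parlier and B. Xu, A topological viewpoint on curves via intersection, arXiv:2308.13880.

\bibitem{PSZ} H. Petyt, D. Spriano and A. Zalloum, Stable cylinders and fine structures for hyperbolic groups and curve graphs, arXiv preprint, 2025.

\bibitem{RS} E. Rips and Z. Sela, Canonical representatives and equations in hyperbolic groups, \emph{Invent. Math.} 120 (1995).

\bibitem{Royden} H. Royden, Automorphisms and isometries of Teichm\"uller space, in \emph{Advances in the theory of Riemann surfaces}, Ann. of Math. Studies 66, 1971.

\bibitem{Sapir} J. Sapir, An extension of the Thurston metric to projective filling currents, arXiv:2210.08130.

\bibitem{Walsh} C. Walsh, The horoboundary and isometry group of Thurston's Lipschitz metric, in \emph{Handbook of Teichm\"uller theory IV}, European Mathematical Society, 2014.

\bibitem{Whyte} K. Whyte, Amenability, bilipschitz equivalence, and the von Neumann conjecture, \emph{Duke Math. J.} 99 (1999).

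\end{thebibliography}

\end{document}
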